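\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm, mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{basic}{Basic Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sH}{\mathsf{H}}
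\newcommand{\sK}{\mathsf{K}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\on}{\operatorname}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\Coh}{\on{Coh}}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\add}{\on{add}}
\newcommand{\mult}{\on{mult}}
\newcommand{\gr}{\on{gr}}
\newcommand{\re}{\on{Re}}
\newcommand{\vol}{\on{vol}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}

\begin{document}

\title[Localization at Every Parameter]{Abelian Localization at Every Parameter for Quantum Symplectic Resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Beilinson--Bernstein theorem for an arbitrary conical symplectic resolution. When the structure sheaf is replaced by a suitable vector bundle, the global sections functor is exact at all dominant parameters, an equivalence at all strictly dominant ones, and a derived equivalence at all regular ones. For the cotangent bundle of a flag variety the bundle is trivial. We also construct a tilting bundle whose quantized endomorphism algebra satisfies abelian localization at every parameter, on a resolution determined by the real part of the parameter. This applies to all symplectic reflection algebras $H_{1,c}$ whose quotient singularity has a projective symplectic resolution.
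\end{abstract}

\maketitle

\section{Introduction}
The localization theorem of Beilinson and Bernstein \cite{BB1, BB2} has hypotheses that can be read off from the parameter. On a flag variety, global sections of twisted $\cD$-modules form an exact functor when the twist is dominant, a derived equivalence when it is regular, and an equivalence when it is both. A long line of work (cf. \cite{GS, KR, MN1, MN2, BPW, BL1, L7}) seeks such a theorem for quantizations of conical symplectic resolutions. McGerty and Nevins \cite{MN1} showed, for a large class of Hamiltonian reductions, that derived localization is equivalent to finite global dimension. For a general resolution, abelian localization is known for sufficiently positive parameters \cite{BPW} and, on a suitable resolution, off an unspecified finite set of hyperplanes \cite{L6}.

In this paper we show that the theorem keeps its original shape on every conical symplectic resolution, provided that global sections are taken with respect to the right vector bundle. We assume no Hamiltonian torus action and no presentation as a Hamiltonian reduction.

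\subsection{Localization Theorem}
Let $X\to Y$ be a conical symplectic resolution, and put $\Lambda=\on{Pic}(X)$ and $\h=\Lambda\otimes\C$. Finitely many linear hyperplanes, the \emph{walls}, cut $\h_\R$ into open \emph{chambers}. Each chamber $C$ is the ample cone of a symplectic resolution $X_C$ of $Y$. Each $\lambda\in\h$ defines a quantization of $X_C$, with category of coherent modules $\Coh_C(\lambda)$.

A $\Gm$-equivariant vector bundle $N$ on $X_C$ without higher self-extensions deforms to an object $\wt N_\lambda$ of $\Coh_C(\lambda)$. This gives an algebra and a functor
\[
\sH_\lambda(N)=\End(\wt N_\lambda)^{\on{op}},\qquad
\Gamma^N_C=\Hom(\wt N_\lambda,-):\Coh_C(\lambda)\longrightarrow \sH_\lambda(N)\text{-mod}.
\]
For $N=\cO$ these are the usual quantization $A_\lambda$ of $Y$ and the usual global sections functor. We work with \emph{compatible families} of such bundles, one on each $X_C$ (Definition \ref{compatible}). For these, $\sH_\lambda(N)$ does not depend on $C$.

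\begin{thm}\label{main}
For every $s\in\h_\Q$ there is a compatible family $\cP=\cP_s$ such that the following hold for all $\lambda\in\h$ and all chambers $C$.
\begin{enumerate}
\item If $\re\lambda-s\in\overline C$, then $\Gamma^\cP_C$ is exact.
\item If $\re\lambda-s\in C$, then $\Gamma^\cP_C$ is an equivalence.
\item If $\lambda-s$ lies on no complexified wall, then $\sH_\lambda(\cP)$ has finite global dimension and $\mathbb{R}\Gamma^\cP_C$ is an equivalence of bounded derived categories.
\end{enumerate}
\end{thm}
\noindent
For the cotangent bundle of a flag variety, the construction gives $\cP_0=\cO$ (Section \ref{flags}). With a suitable choice of $s$ there are no singular parameters at all:

\begin{thm}\label{main tilting}
There are a point $s\in\h_\Q$ and a compatible family $\cT$ of tilting bundles such that
\[
\Gamma^\cT_C:\Coh_C(\lambda)\longrightarrow\sH_\lambda(\cT)\text{\emph{-mod}}
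\]
is an equivalence whenever $\re\lambda-s\in\overline C$. In particular, for every $\lambda\in\h$, abelian localization holds for $\sH_\lambda(\cT)$ on some $X_C$.
\end{thm}
\noindent
Twisting by line bundles then gives a translation principle.

\begin{corollary}
If $\chi\in\Lambda$, and $\re\lambda$ and $\re\lambda+\chi$ lie in the same cone $s+\overline C$, then $\sH_\lambda(\cT)$ and $\sH_{\lambda+\chi}(\cT)$ are Morita equivalent.
\end{corollary}

For quotient singularities one can take $\cT$ to be a Procesi bundle. In Section \ref{sra section} we deduce:

\begin{corollary}\label{sra}
Let $G\subset Sp(V)$ be a finite group such that $V/G$ has a projective symplectic resolution. For every parameter $c$, spherical or not, the category of finitely generated modules over the symplectic reflection algebra $H_{1,c}$ of \cite{EG} is equivalent to the category of coherent modules over a quantized symplectic resolution of $V/G$.
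\end{corollary}

The closest earlier results are due to Losev. Tilting bundles on $X$ were constructed by Kaledin \cite{K2}, and their quantizations always satisfy \emph{derived} localization \cite{GL, L7}. Losev \cite{L7} proves abelian localization for them away from the singular hyperplanes of $A_\lambda$, assuming that the bundle has a summand of rank one. He expects it to hold on a larger locus. He also proved Corollary \ref{sra} for cyclotomic Cherednik algebras, using category $\cO$ \cite{L3}.

Our theorems concern $\sH_\lambda(\cP)$ and $\sH_\lambda(\cT)$. These are Morita equivalent to $A_\lambda$ far enough along each ample ray, but we do not prove that $\cO$ is a summand of $\cP_0$. Nor do we determine the singular parameters of $A_\lambda$, for which see the conjectures in \cite{BL1, L7}. The construction of the bundles involves the choice of a large prime.

\subsection{Methods}
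Following \cite{BMR, BK2, K2}, we reduce the quantization modulo $p$ and split the resulting Azumaya algebra. This turns each line bundle $L_\chi$ into a bundle $\Phi(L_\chi)$ of rank $p^n$, where $2n=\dim X$. The bundle $\cP_s$ is made of those summands of $\Phi(L_{(p-1)s})$ whose multiplicity has order $p^n$.

When $s$ moves along a ray, the normalized multiplicities converge to continuous piecewise polynomial functions (Section \ref{densities}). They are the central charges in the conjectural picture of Anno--Bezrukavnikov--Mirkovi\'c and Bezrukavnikov--Okounkov \cite{ABM}. We get their continuity from a uniform Hilbert--Kunz estimate of the kind used in \cite{Tu}. The outcome is a chain of tilting bundles. Where two of them meet, at a point $w$, the class $e^w\on{td}(X)^{-1/2}$ is a combination of their common summands.

Far along the chain, the tilting bundles quantize to projective objects. To propagate this back, we show that the common summands quantize to a generator (Section \ref{generation}). A module orthogonal to them would force $\int_Z(\re\lambda-w)^{\dim Z}=0$ for an effective cycle $Z$, although $\re\lambda-w$ is ample. This formula is a version of the algebraic index theorem \cite{BNT}. We prove it by reduction modulo a second prime, with dimension estimates like those of \cite{BMR, BL2}. An appendix (Section \ref{appendix}) supplies the facts about centers and Brauer groups.

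\section{Symplectic Resolutions and Their Quantizations}
In this section we fix notation and collect formal properties of quantized vector bundles.

\begin{basic}
$Y$ is a normal affine variety of dimension $2n>0$ with a faithful $\Gm$-action, for which $\C[Y]$ is nonnegatively graded and $\C[Y]_0=\C$. The map $\pi:X\to Y$ is a projective equivariant resolution, and $X$ has a symplectic form of weight $d>0$.
\end{basic}

\subsection{Chambers}
We use the following facts; see \cite{K1, N1} and the summary in \cite[\S2.1]{L7}. The map $\pi$ is semismall, $H^i(X,\cO)=0$ for $i>0$, and $\Lambda$ is a lattice in $\h=H^2(X,\C)$. There is a universal graded Poisson deformation $\cX\to\h$, where $\h^*$ has weight $d$. Let $\cY$ be its affinization.

For each chamber $C$ there is a projective birational map $\cX_C\to\cY$. Its central fiber $X_C$ is a conical symplectic resolution of $Y$, with universal deformation $\cX_C$. All these maps are isomorphisms over the union $U\subset\cY$ of the smooth loci of the fibers. The complement of $U$ has codimension at least $2$ in $\cX_C$. It has codimension at least $3$ in $\cY$, since the fibers are normal and generically smooth. Restriction to $U$ identifies all the Picard groups with $\Lambda$, and the ample cone of $X_C$ with $C$.

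Write $L_\chi$ for the line bundle of class $\chi$. The Cox ring $S=\bigoplus_\chi H^0(U,L_\chi)$ is finitely generated, and each $\cX_C$ is the quotient of an open subset of $\Spec S$ by a free torus action (cf. \cite{HK}).

For each chamber we fix $\theta\in\Lambda\cap C$ and put $L=L_\theta$. When the chamber is fixed, we drop it from the notation. \emph{Everywhere in the paper, $\re$ may denote any $\Q$-linear map $\C\to\R$ that fixes $1$}, extended to a map $\h\to\h_\R$.

\subsection{The Quantized Cox Ring}
Let $\hbar$ have weight $d$. The scheme $\cX$ has a canonical graded quantization $\cA$ over $\C[\h][[\hbar]]$ \cite{BK1}. It carries a $\C[\h]$-linear anti-involution $\sigma$ that negates $\hbar$ and is the identity modulo $\hbar$ \cite[\S2.3]{L1}. Each $L_\chi$ has a unique quantization to an invertible $\cA$-bimodule $\wt L_\chi$ with
\[
[h,a]=\hbar\langle h,\chi\rangle a\qquad(h\in\h^*,\ a\in\wt L_\chi).
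\]
The span $\cD_\chi$ of its homogeneous global sections does not depend on the chamber. For these statements see \cite[\S6.3]{BPW} and \cite[\S2.4]{L4}.

Computing on a chamber where $\chi$ is nef, so that $H^1(L_\chi)=0$, gives $\cD_\chi/\hbar=S_\chi$. By uniqueness, $\cD=\bigoplus\cD_\chi$ is an algebra to which $\sigma$ extends. It is finitely generated because $S$ is. Microlocalizing $\cD$ recovers $\cA$ and the $\wt L_\chi$ on every $\cX_C$.

The quotient $\cA_\lambda=\cA/(h-\hbar\langle h,\lambda\rangle)_{h\in\h^*}$ is a graded quantization of $X_C$. Setting $\hbar=1$ gives a sheaf of filtered algebras, and $\Coh_C(\lambda)$ is its category of coherent left modules. Tensoring with $\wt L_\chi$ is an equivalence $\Coh(\lambda)\simeq\Coh(\lambda+\chi)$, which we call \emph{twisting}.

\subsection{Pretilting Bundles}
An equivariant vector bundle $N$ on $X$ is \emph{pretilting} if $\Ext^i(N,N)=0$ for $i>0$. It is \emph{tilting} if it also generates the derived category. A pretilting bundle extends uniquely to $\cX$, and then to a graded locally free $\cA$-module $\wt N$. We write $\wt N_\lambda$ for its specialization. The algebra $\sH_\lambda(N)$ is filtered, with associated graded $\End(N)^{\on{op}}$.

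\begin{defn}\label{compatible}
A \emph{compatible family} consists of pretilting bundles on all the $X_C$ whose extensions to the $\cX_C$ are equivariantly isomorphic over $U$.
\end{defn}

\begin{lemma}\label{depth}
If $N$ is pretilting, its extension to $\cX$ satisfies $H^1(U,\sEnd\,N)=0$. For a compatible family, $\End(N)$ and $\sH_\lambda(N)$ do not depend on the chamber.
\end{lemma}
\begin{proof}
The self-dual bundle $\sEnd\,N$ on $\cX$ has no higher cohomology, and $\omega_\cX$ is trivial. By Grothendieck duality its global sections form a maximal Cohen--Macaulay module on $\cY$. As $\cY\smallsetminus U$ has codimension at least $3$, the vanishing follows. Hence the quantizations $\wt N$ agree over $U$. Endomorphisms of $N$ and $\wt N$ on $\cX_C$ can be computed on $U$, and they commute with specialization.
\end{proof}

\begin{lemma}\label{resolution}
Let $N$ be pretilting. There are an integer $J$ and exact sequences of equivariant bundles on $X$
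\[
0\to K\to F_{2n}\to\dots\to F_0\to N\to0,\qquad
0\to N\to F^0\to\dots\to F^{2n}\to K'\to0,
\]
in which each $F_i$ and each $(F^i)^*$ is a sum of copies of some $L^{-j}$ with $0<j\le J$. After tensoring with any line bundle, both lift to exact sequences of locally free modules over any graded quantization of $X$.
\end{lemma}
\begin{proof}
Put $K_0=N$. Given $K_i$, use Serre's theorems to choose a surjection $F_i\to K_i$ with $H^1(F_i^*\otimes K_i)=0$, and let $K_{i+1}$ be its kernel. If $K_i$ has been quantized, the surjection lifts, and the kernel of the lift quantizes $K_{i+1}$. For the second sequence, apply this to $N^*$ and right modules, and dualize.
\end{proof}

An object of $\Coh(\lambda)$ is a \emph{generator} if every object is a quotient of a finite sum of copies of it.

\begin{lemma}\label{generators}
Let $N$ be pretilting and $\lambda\in\h$.
\begin{enumerate}
\item If $\wt N_\lambda$ is a generator, then it is projective and $\Gamma^N$ is an equivalence.
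\item For all integers $q\gg0$, $\wt\cO_{\lambda+q\theta}$ is a generator and $\wt N_{\lambda+q\theta}$ is projective.
\end{enumerate}
\end{lemma}
\begin{proof}
For locally free $\wt F$, the functors $\Ext^i(\wt F,-)=H^i(X,\sHom(\wt F,-))$ vanish for $i>2n$. In (1), every object has a resolution by sums of copies of $\wt N_\lambda$, which has no higher self-extensions. So $\Ext^{i}(\wt N_\lambda,-)=0$ for $i>0$, and (1) is Morita theory.

The first assertion of (2) is \cite[Corollary B.1]{BPW}. By twisting and the proof of (1), the quantizations of the $F^i$ in Lemma \ref{resolution} have no higher Ext into any object when $q\gg0$. Thus $\Ext^i(\wt N,-)=\Ext^{i+2n+1}(\wt K',-)=0$ for $i>0$.
\end{proof}

\subsection{Conventions on Grothendieck Groups}
We grade $K_0(X)_\Q$ so that the Adams operation $\psi_p$ acts by $p^i$ in degree $i$. Duality $x\mapsto x^*$ acts there by $(-1)^i$. We write $\chi$ for the logarithm of $[L_\chi]$, so that $[L_\chi]=e^\chi$. Let $\tau$ be the class with Chern character $\on{td}(X)^{1/2}$. Since $c_1(X)=0$, we have $\tau^*=\tau$.

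Let $\sK\subset K_0(X)$ be the subring spanned by the classes of equivariant bundles. Then $\sK_\Q$ is a graded subring containing $\tau^{\pm1}$ and $\h_\Q$.

\section{Reduction to Positive Characteristic}
In this section we define the operation $\Phi$ and use it to produce tilting bundles.

\subsection{Reductions}
Choose a finitely generated subring $R\subset\C$, smooth over $\Z[1/2d]$, over which $\cD$, $\sigma$ and the symplectic schemes $\cX_C$ are defined. Since $S$ is finitely presented, we can arrange that $\cD_R/\hbar=S_R$ is flat over $R$. Microlocalization then defines $\cA$ and the $\wt L_\chi$ over every $R$-algebra.

A \emph{reduction} is a homomorphism $R\to k=\overline{\F}_p$. We enlarge $R$ finitely many times without comment. By generic freeness, any finite list of coherent sheaves, maps and cohomology modules is then compatible with all reductions. This applies to Lemma \ref{resolution}.

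Finitely many morphisms between objects $\wt N_\lambda$ can also be defined over $R$. Indeed, such a morphism is a finite sum of homogeneous ones. Coherent cohomology has weights bounded below, so each weight space of $\Hom(\wt N,\wt N')$ is computed modulo a power of $\hbar$. It therefore commutes with flat base change.

Given a reduction, let $Z=k[Y^{(1)}]\subset k[Y]$ be the subring of $p$-th powers, and $\m\subset Z$ the ideal of the origin. Put $\wh X=X^{(1)}\times_{Y^{(1)}}\Spec\wh Z$, where $\wh Z$ is the $\m$-adic completion. Define $\wh\cX$ from $\cX$ and $\cY$ in the same way. The Frobenius twist $X^{(1)}$ is a base change of $X_R$, so bundles defined over $R$ give bundles on $\wh X$, which we denote by the same letters.

If $M$ is a fixed finitely generated graded $\C[Y]$-module of dimension at most $\delta$, Noether normalization gives a constant $\kappa$ with
\begin{equation}\label{HK}
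\dim_k M_k/\m M_k\le\kappa\,p^{\delta}\qquad\text{for all reductions.}
\end{equation}

\subsection{The Operation $\Phi$}
The next theorem is proved in Section \ref{appendix}.

\begin{thm}\label{azumaya}
The following hold for every reduction.
\begin{enumerate}
\item The sheaf $\cA_0$ contains $\cO_{X^{(1)}}[[\hbar]]$ as a central subalgebra. A graded locally free $\cA_0$-module $\wt N$ is the completion of an equivariant bundle on $X^{(1)}\times\mathbb{A}^1$; let $\mathscr N$ be its fiber at $\hbar=1$. The algebra $\sA$ obtained in this way from $\cA_0$ is Azumaya of rank $p^{2n}$.
\item On $\wh X$ we have $\sA\cong\sEnd(E)$ for a vector bundle $E\cong E^*$.
\item For $N$ pretilting, define a bundle $\Phi(N)$ on $\wh X$ by $\mathscr N\cong E\otimes\Phi(N)$. The bundles $E$ can be chosen so that, for each $\chi$, the bundles $\Phi(L_\chi)$ extend to bundles on the $\wh\cX_C$ that agree over $U$.
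\end{enumerate}
\end{thm}

\begin{lemma}\label{phi}
Let $N$ be pretilting and $\chi\in\Lambda$.
\begin{enumerate}
\item $\Phi(N\otimes L_\chi)$ has no higher self-extensions, and its opposite endomorphism algebra is the $\m$-adic completion of $\sH_{-\chi}(N)_k$.
\item $\Phi(N\otimes L_{p\chi})\cong\Phi(N)\otimes L_\chi$.
\item In $K_0(\wh X)_\Q$ we have $[\Phi(N)]=p^n\tau^{-1}\psi_p^{-1}(\tau[N])$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from Morita equivalence and twisting. For (2), tensoring $\wt N_0$ over $\cO_{X^{(1)}}$ with $L_\chi$ gives a quantization of $N\otimes L_{p\chi}$.

For (3), let $F:X_k\to X^{(1)}$ be the Frobenius map. The fiber of $\wt N_0$ at $\hbar=0$ is $F_*N$. Homotopy invariance and Riemann--Roch give
\[
[E][\Phi(N)]=[F_*N]=p^{2n}\tau^{-2}\psi_p^{-1}(\tau^2[N]).
\]
For $N=\cO$ the left side is $[E]^2$. A class of positive rank has at most one square root of positive rank, so $[E]=p^n\tau^{-1}\psi_p^{-1}(\tau)$. Now divide.
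\end{proof}

\subsection{Tilting Bundles}
Bundles on $\wh X$ satisfy the Krull--Schmidt theorem. We write $\add B$ for the class of summands of sums of copies of $B$, and $\mult(P,B)$ for the multiplicity of an indecomposable $P$ in $B$. A bundle $T$ on $\wh X$ is tilting if it generates and has no higher self-extensions. Then $\mathbb{R}\Hom(T,-)$ identifies $D^b(\on{coh}\wh X)$ with the bounded derived category of finitely generated $\End(T)^{\on{op}}$-modules. In particular the distinct indecomposable summands of $T$ form a basis of $K_0(\wh X)$.

From now on $J$ is the integer of Lemma \ref{resolution} for $N=\cO$.

\begin{lemma}\label{run}
Let $\chi\in\Lambda$ and $E(j)=\Phi(L_{\chi-j\theta})$. If $\add E(j)$ is constant for $J$ consecutive values of $j$, then these $E(j)$ are tilting.
\end{lemma}
\begin{proof}
The lifted sequences of Lemma \ref{resolution} give exact sequences of bundles on $\wh X$. Their classes lie in groups $\Ext^{2n+1}$, which vanish. So $E(j)$ lies in the thick subcategory generated by $E(j+1),\dots,E(j+J)$, and in the one generated by $E(j-1),\dots,E(j-J)$. Hence $J$ consecutive terms generate all of them. By Lemma \ref{phi}(2) these include $E(0)\otimes L^i$ for all $i\in\Z$, and such a collection generates the derived category.
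\end{proof}

\begin{lemma}\label{generic}
Let $s\in\h_\Q$, and let $N_1,\dots,N_\nu$ be pretilting bundles defined over $R$. There is a nonzero $b\in R[t]$ with the following property. For any reduction, if $-\chi=s+t\theta$ in $\Lambda\otimes k$ and $b(t)\ne0$, then
\[
\Phi(N_i\otimes L_\chi)\in\add\Phi(L_\chi)=\add\Phi(L_{\chi-\theta})\qquad\text{for all }i.
\]
\end{lemma}
\begin{proof}
By Lemma \ref{generators} there is $t_0\in\C$, transcendental over $R$, such that at $\lambda=s+t_0\theta$ the quantizations of $\cO$ and $L^{-1}$ are projective generators and those of the $N_i$ are projective. The resulting split embeddings are defined over a finitely generated extension $R'$ of $R[t_0]$. By Chevalley's theorem there is $b\ne0$ such that every homomorphism $R[t_0]\to k$ not killing $b(t_0)$ extends to $R'$. Reduce the embeddings and twist by $\chi$.
\end{proof}

\subsection{Lifting}
We return to characteristic zero as in \cite{BK2, K2}. Fix a reduction, and let $W$ be the ring of Witt vectors of $k$. Since $R$ is smooth, the homomorphism $R\to k$ that defines $X^{(1)}$ lifts to $R\to W$, and a very general lift is injective. Fix such a lift, and an embedding $W\subset\C$ over $R$.

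\begin{lemma}\label{lift}
Every bundle $P$ on $\wh X$ without higher self-extensions determines a pretilting bundle $P^\natural$ on $X$, up to shifts of weights. This commutes with direct sums and with tensoring by $L_\chi$. Moreover:
\begin{enumerate}
\item Bundles on the $\wh X_C$ whose extensions to the $\wh\cX_C$ agree over $U$ lift to a compatible family.
\item If $T$ is tilting, so is $T^\natural$. If $G$ is an equivariant bundle defined over $R$, and $[G]=\sum a_P[P]$ in the basis of summands of $T$, then $[G]=\sum a_P[P^\natural]$ in $\sK$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite{V}, an indecomposable bundle on $\wh X$ without self-extensions has a $\Gm$-equivariant structure, unique up to a character. It therefore comes from an equivariant bundle on $X^{(1)}$. Vanishing of $\Ext^1$ and $\Ext^2$ and the existence theorem extend it uniquely to an equivariant bundle $P_W$ on $\cX_W$, without higher self-extensions. Restrict to $X_W$ and extend scalars to $\C$.

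In (1), transport the equivariant structure from one chamber to the others through $U$. The proof of Lemma \ref{depth} works over $k$, so the lifts agree over $U$ modulo $p^i$, compatibly for all $i$. Each weight space of $H^0(\cX_{C,W},P_W)$ is the limit of the weight spaces modulo $p^i$, and these can be computed on $U$. So this module does not depend on $C$, and it determines $P_W|_U$.

In (2), take a minimal graded projective resolution of $\mathbb{R}\Hom(T_W,G_W)$ on $X_W$. Reduction and completion give a minimal resolution over $\End(T)$, so it is finite. We obtain a finite complex of sums of the $P_W$ mapping to $G_W$, and the map is a quasi-isomorphism on $\wh X$. The support of its cone is closed, is $\Gm$-stable, and misses the fiber over the origin in characteristic $p$. Hence it is empty. This proves the identity in $\sK$. Taking $G=L^i$ shows that $T^\natural$ generates.
\end{proof}

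For a suitable reduction with $p$ large, Lemmas \ref{run}, \ref{generic} and \ref{lift} produce a tilting bundle on $X$, as in \cite{K2}. For each chamber we fix one, and call its summands $N_1,\dots,N_\nu$. Taking minimal resolutions over $\C$ shows that \emph{$\sK$ is spanned by the $[N_i]$}. After enlarging $R$, every reduction gives a ring homomorphism $\sK\to K_0(\wh X)$ compatible with Adams operations, and $\bigoplus N_i$ is tilting on $\wh X$. In particular the rank of $K_0(\wh X)$ is bounded independently of the reduction.

\section{Multiplicities}\label{densities}
In this section we study the decomposition of $\Phi(L_\chi)$ as $p\to\infty$.

\subsection{A Continuity Estimate}
\begin{lemma}\label{continuity}
Let $N$ be pretilting of rank $r$. There is a constant $\kappa$ such that
\[
\big|\mult(P,\Phi(N\otimes L_\chi))^2-r^2\mult(P,\Phi(L_\chi))^2\big|\le\kappa\,p^{2n-1}
\]
for all reductions, all $\chi\in\Lambda$ and all indecomposable $P$.
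\end{lemma}
\begin{proof}
We first find homogeneous maps $u:\cA^r\to\wt N$ and $v:\wt N\to\cA^r$ on $\cX$ whose symbols are invertible at the generic point of $X$. For $q\gg0$, the bundles $N\otimes L^q$ and $N^*\otimes L^q$ on $\cX$ are globally generated and have no $H^1$. Their sections lift to maps $\wt L_{-q\theta}\to\wt N$ and $\wt N\to\wt L_{q\theta}$. Compose these with a homogeneous element of $\cD_{-q\theta}$ whose symbol is nonzero on $X$; one exists because $X$ meets the quasi-affine set $U$. Select $r$ maps in each direction with generically independent symbols. The $\Gm$-action is faithful, so we can equalize their weights by multiplying by elements of $\cD_0$. This gives $u$ and $v$, which we define over $R$.

Let $B=\End(\wt N_{-\chi})$ over $k$, and let $g=uv\in B$. Put
\[
\alpha=\mult(P,\Phi(N\otimes L_\chi)),\qquad \beta=r\mult(P,\Phi(L_\chi)).
\]
By Lemma \ref{phi}(1), $P$ defines a surjection $B/\m B\to\on{Mat}_\alpha(k)$. The image of $g$ has rank at most $\beta$, because $g$ factors through $\Phi(L_\chi)^{\oplus r}$. Thus
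\[
\alpha(\alpha-\beta)\le\dim B/(gB+\m B)\le\dim M_k/\m M_k,
\]
where $M$ is the quotient of $\End(N)$ by the right ideal generated by the symbol of $g$. This is a fixed module of dimension at most $2n-1$, so \eqref{HK} bounds the right side by a multiple of $p^{2n-1}$. Using $vu$ bounds $\beta(\beta-\alpha)$ in the same way, and the lemma follows.
\end{proof}

We choose $R$ so that the lemma holds for $L^{-1}$ and the $N_i$ on every chamber. It stays fixed for the rest of this section.

\subsection{Limits Along a Ray}
A sequence of reductions is \emph{admissible} if each nonzero element of $R$ eventually has nonzero image, and each positive integer eventually divides $p-1$. Such sequences exist by Dirichlet's theorem. Limits below are taken along the sequence, and we discard finitely many terms when convenient.

Fix $s\in\h_\Q$. For $j\in\Z$ and $P$ indecomposable, put
\[
E(j)=\Phi(L_{(p-1)s-j\theta}),\qquad \mu_P(j)=p^{-n}\mult(P,E(j))\in[0,1].
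\]

\begin{prop}\label{chain}
Every admissible sequence has a subsequence for which the following holds on each chamber. There are an integer $r$ and real numbers $0=w_0<w_1<\cdots$ with $w_{a+r}=w_a+1$. For each reduction there are tilting bundles $T_1,T_2,\dots$ among the $E(j)$, with $T_{a+r}=T_a\otimes L^{-1}$. Define polynomials $c_{a,P}$ by
\begin{equation}\label{expansion}
\tau^{-1}e^{s-t\theta}=\sum_P c_{a,P}(t)\,[P],
\end{equation}
where $c_{a,P}=0$ unless $P$ is a summand of $T_a$. Then:
\begin{enumerate}
\item For fixed $a$, the $c_{a,P}$ lie in a finite set that does not depend on the reduction.
\item If $j/p\to w\in[w_{a-1},w_a]$, then $\mu_P(j)-c_{a,P}(w)\to0$, uniformly in $P$.
\item $c_{a,P}(w_a)=c_{a+1,P}(w_a)$ for all $a\ge1$ and all $P$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $b$ from Lemma \ref{generic}. Since $-(p-1)s=s$ in $\Lambda\otimes k$, that lemma applies to $E(j)$ unless $j$ lies in one of at most $\deg b$ classes modulo $p$. On a subsequence, we can choose the $w_a$ and numbers $\epsilon_p\to0$ so that $j/p$ is within $\epsilon_p$ of some $w_a$ for every excluded $j\ge0$. Let
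\[
I_a=\{j : w_{a-1}+\epsilon_p<j/p<w_a-\epsilon_p\}.
\]
On $I_a$ the class $\add E(j)$ is constant, so these $E(j)$ are tilting by Lemma \ref{run}. Choose $j_a\in I_a$ with $j_{a+r}=j_a+p$, and put $T_a=E(j_a)$. Periodicity is Lemma \ref{phi}(2).

Write $\tau^{-1}e^s=\sum q_i[N_i]$ with $q_i\in\Q$, so that $\sum q_i\on{rk}N_i=1$. By Lemma \ref{phi}(3),
\[
\sum q_i\,[\Phi(N_i\otimes L_{(p-1)s-j\theta})]=p^n\tau^{-1}\psi_p^{-1}(e^{ps-j\theta})=p^n\tau^{-1}e^{s-(j/p)\theta}.
\]
For $j\in I_a$ all the bundles on the left lie in $\add T_a$. Comparing coefficients of $[P]$ and using Lemma \ref{continuity}, we get
\begin{equation}\label{approx}
c_{a,P}(j/p)=\mu_P(j)+O(p^{-1/2})\qquad(j\in I_a).
\end{equation}
So the $c_{a,P}$ are uniformly bounded on sets that become dense in $[w_{a-1},w_a]$. They have degree at most $2n$. Their coefficients have bounded denominators, because the summands of $T_a$ form a $\Z$-basis of $K_0(\wh X)$. This proves (1).

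Lemma \ref{continuity} for $N=L^{-1}$ gives $|\mu_P(j)^2-\mu_P(j')^2|\le\kappa|j-j'|/p$ for all $j$ and $j'$. Together with \eqref{approx} and (1), this proves (2). By (2), the two sides of (3) differ by a quantity tending to zero. By (1) they lie in a finite set, so they are eventually equal. Periodicity reduces (3) to finitely many $a$.
\end{proof}

For $a\ge0$, let $Q_a$ be the direct sum of the indecomposables $P$ with $c_{a+1,P}(w_a)\ne0$.

\begin{corollary}\label{common}
\mbox{}
\begin{enumerate}
\item $Q_a$ is a summand of $T_{a+1}$, and of $T_a$ if $a\ge1$.
\item In $\sK_\R$, the class $\tau^{-1}e^{s-w_a\theta}$ is a linear combination of summands of $Q_a^\natural$.
\item As the chamber varies, the bundles $Q_0^\natural$ form a compatible family.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (1) follows from Proposition \ref{chain}(3), and (2) follows from \eqref{expansion} and Lemma \ref{lift}(2). By Proposition \ref{chain}(1) and (2), for every sufficiently small fixed $\epsilon>0$ we eventually have
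\begin{equation}\label{large}
Q_0=\bigoplus\{P:\mu_P(0)\ge\epsilon\}.
\end{equation}
The decomposition of $E(0)$ extends uniquely to $\wh\cX_C$, and there it can be read off over $U$. So (3) follows from Theorem \ref{azumaya}(3) and Lemma \ref{lift}(1).
\end{proof}

\section{A Criterion for Generation}\label{generation}
In this section we fix a chamber and prove the following statement in characteristic zero.

\begin{thm}\label{criterion}
Let $Q$ be pretilting and $w\in\h_\R$. Suppose that $\tau^{-1}e^w$ is a real linear combination of classes of summands of $Q$. If $\re\lambda-w\in C$ and $\wt Q_\lambda$ is projective, then $\wt Q_\lambda$ is a generator.
\end{thm}

\subsection{The Functional of a Trace Ideal}
Twisting replaces $(Q,w,\lambda)$ by $(Q\otimes L^q,\,w+q\theta,\,\lambda+q\theta)$. By Lemma \ref{generators} we may therefore assume that the quantizations of $\cO,L^{-1},\dots,L^{-J}$ at $\lambda$ are generators, and that those of the $N_i$ are projective. Then $\Coh(\lambda)\simeq A\text{-mod}$, where $A=A_\lambda$.

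Suppose that $\wt Q_\lambda$ is not a generator. Its trace ideal $I\subset A$ is then proper, and it is generated by the entries of an idempotent matrix. Put
\[
\overline A=A/I,\qquad \delta=\dim\gr\overline A,\qquad m=\lfloor n-\delta/2\rfloor.
\]
By semismallness, the fiber of $\pi$ over the generic point of a $\delta$-dimensional subvariety has dimension at most $m$.

Consider finitely generated modules $B$ of dimension at most $\delta$, either graded or with a good filtration. Let $\se(B)\in\Q_{\ge0}$ be the limit of $\delta!\,i^{-\delta}\dim B_{\le i}$. It is additive and does not depend on the good filtration.

Let $M\in\Coh(\lambda)$ correspond to $\overline A$. Filter it as a quotient of $\wt\cO_\lambda$, and put $\cG=\gr M$. This sheaf is supported over $\Spec\gr\overline A$. Define $\phi:\sK\to\Q$ by
\[
\phi(G)=\sum_i(-1)^i\se\big(H^i(X,G\otimes\cG)\big).
\]
Thus $\phi$ is a positive combination of Euler characteristics on the fibers over the generic points of the $\delta$-dimensional components of $\Spec\gr\overline A$. In particular it vanishes in degrees greater than $m$.

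If $\wt N_\lambda$ is projective, then
\begin{equation}\label{euler}
\phi(N^*)=\se\big(\Hom(\wt N_\lambda,M)\big).
\end{equation}
To see this, let $H^i$ be the cohomology of the Rees sheaf of $\sHom(\wt N_\lambda,M)$, with Rees parameter $z$. There are exact sequences
\[
0\to H^i/zH^i\to H^i(X,N^*\otimes\cG)\to\ker(z|H^{i+1})\to0,
\]
and the $H^i$ are finitely generated right modules over the Rees algebra of $\overline A$. Their $z$-torsion cancels in the alternating sum, and $H^i$ is torsion for $i>0$.

\begin{prop}\label{purity}
If $x\in\sK_\Q$ is homogeneous of degree less than $m$, then $\phi(\tau^{-1}e^{-\lambda}x)=0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{criterion}]
By \eqref{euler}, $\phi(1)=\se(\overline A)>0$. So Proposition \ref{purity} implies that $\phi$ is nonzero in degree $m$. Hence $\cG$ has $m$-dimensional support on one of the fibers above, and the rational form $\vol(\xi)=\phi(\xi^m)/m!$ is positive on the ample cone $C$. The proposition also gives
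\[
\phi(\tau^{-1}e^{-u})=\vol(\lambda-u)\qquad(u\in\h).
\]
The left side is a polynomial in $u$ with rational coefficients. Looking in degree $m-1$, we see that the derivative $\partial_\lambda\vol$ has rational coefficients. Applying $\re$ to them gives $\partial_{\re\lambda}\vol=\partial_\lambda\vol$. So $\vol$ is invariant under translation by $\lambda-\re\lambda$, and
\[
\phi(\tau^{-1}e^{-w})=\vol(\re\lambda-w)>0.
\]
On the other hand $\Hom(\wt Q_\lambda,M)=0$. By \eqref{euler}, $\phi$ kills the dual of every summand of $Q$, and hence kills $\tau^{-1}e^{-w}$. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{purity}}
Choose $D$ so that $\sK[1/D]$ is a free graded $\Z[1/D]$-module containing $\tau^{\pm1}$, $\Lambda$ and $1/(2n)!$. Fix a homogeneous basis. Realize $\wt N_{i,\lambda}$ as a summand of $\wt\cO_\lambda^{\,r}$, with idempotent $\varepsilon_i\in\on{Mat}_r(A)$. Then
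\begin{equation}\label{values}
\phi(N_i^*)=\se(\varepsilon_i\overline A{}^r).
\end{equation}
Choose $R$ to contain $1/D$ and the coordinates of $\lambda$. We require that these splittings, the idempotent defining $I$, and splittings that express the quantizations of $\cO,\dots,L^{-J}$ as summands of sums of one another are defined over $R$. We also require $\gr\overline A$ and the $\gr(\varepsilon_i\overline A{}^r)$ to be free over $R$.

Consider a reduction that factors through a prime field $\F_\ell$. Every finitely generated subring of $\C$ has such reductions, by Chebotarev's theorem. Choose $\chi\in\Lambda$ with $\lambda=-\chi$ in $\Lambda\otimes\F_\ell$. By Lemma \ref{run}, $T=\Phi(L_\chi)$ is tilting. The algebra $A_k$ is finite over $Z$, and its completion is $\End(T)^{\on{op}}$.

\medskip\noindent
\emph{Step 1: the support of $\overline A_k$ in $Y^{(1)}$ is a cone.}
The algebra $A_k$ consists of the global sections of an Azumaya algebra $\sA'$ on $X^{(1)}$, the twist of $\sA$. Neither $\sA'$ nor $\cO$ has higher cohomology. So $H^1(\sA'/\cO)=0$, and $\sA'$ has no nontrivial infinitesimal deformations.

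Consequently the automorphism of $Z[\epsilon]/\epsilon^q$ given by $1+\epsilon\in\Gm$ extends to an automorphism $\gamma$ of $A_k[\epsilon]/\epsilon^q$ that is trivial modulo $\epsilon$. Since $I_k=I_k^2$,
\[
\gamma(I_k)=\gamma(I_k)^q\subset(I_k,\epsilon)^q\subset I_k[\epsilon].
\]
As $q$ is arbitrary, $I_k\cap Z$ is homogeneous.

\medskip\noindent
\emph{Step 2: decomposition of $\phi$.}
Let $y$ be the generic point of a $\delta$-dimensional component of the support. By Step 1 it specializes to the origin, so it lifts to a point $\wh y$ of $\Spec\wh Z$. Choose a finite extension $k'$ of the residue field of $\wh y$ over which all simple modules $V$ of $\overline A_k\otimes_Zk'$ are absolutely simple. Semicontinuity and \eqref{HK} give
\begin{equation}\label{small}
(\dim_{k'}V)^2\le\dim_k\overline A_k/\m\overline A_k\le\kappa\,\ell^{\delta}\le\kappa\,\ell^{2(n-m)}.
\end{equation}

Localize the tilting equivalence for $T$ at $\wh y$. Then $V$ corresponds to a bounded complex $\mathcal V$, with an action of $k'$, supported on the fiber over $\wh y$. The functional
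\[
f(G)=\sum(-1)^i\dim_{k'}H^i(G\otimes\mathcal V)
\]
on $K_0(\wh X)$ is integer-valued, and it vanishes in degrees greater than $m$. Define $\phi_V:\sK\to\Q$ by
\begin{equation}\label{phiV}
\phi_V(\tau^{-1}e^\chi x)=\ell^{\,n-j}f(\tau^{-1}x)\qquad\text{for $x$ of degree $j$.}
\end{equation}
By Lemma \ref{phi}(3),
\[
\phi_V(N_i^*)=f\big(\Phi(N_i\otimes L_\chi)^*\big)=\dim_{k'}\varepsilon_iV^r.
\]

The number \eqref{values} is unchanged by reduction, so it equals
\[
\sum_y\se(Z/y)\,\on{length}_{Z_y}(\varepsilon_i\overline A{}_k^r)_y .
\]
Take a composition series of the left module $(\overline A_k)_y$, and extend the scalars of its factors to $k'$. This writes $\phi(N_i^*)$ as a combination of the $\phi_V(N_i^*)$, with coefficients independent of $i$. The $N_i^*$ span $\sK$, so \emph{$\phi$ is a linear combination of the $\phi_V$}.

\medskip\noindent
\emph{Step 3: integrality.}
Put $g_V=\ell^{\,m-n}\phi_V$. By \eqref{phiV} it maps $\sK[1/D]$ to $\Z[1/D]$. Since $\phi_V(\sK)\subset\Z$ and $\ell\nmid D$, it maps $\sK$ to $\Z$. By \eqref{small}, $|g_V(N_i^*)|\le r\sqrt\kappa$. So $g_V$ lies in a finite subset of $\Hom(\sK,\Z)$ that does not depend on the reduction.

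For $g$ in this finite set and $x$ in our basis, $g(\tau^{-1}e^{-\lambda}x)$ is an element of $R$. Invert those of these finitely many elements that are nonzero, and only then choose the reduction. If $x$ has degree $j<m$, the image of $g_V(\tau^{-1}e^{-\lambda}x)$ in $\F_\ell$ is the class of
\[
g_V(\tau^{-1}e^{\chi}x)=\ell^{\,m-j}f(\tau^{-1}x),
\]
which is zero. Hence $g_V(\tau^{-1}e^{-\lambda}x)=0$ for every $V$. By Step 2, the proposition follows. \hfill\qedsymbol

\section{Abelian Equivalence}

\subsection{Proof of Theorem \ref{main}}\label{proof main}
Apply Proposition \ref{chain}, and fix one reduction far along the subsequence. Put $\cP=Q_0^\natural$. This is a compatible family by Corollary \ref{common}(3). Below, $\wt T_a$ and $\wt Q_a$ denote the quantizations of $T_a^\natural$ and $Q_a^\natural$ at $\lambda$.

Suppose that $\re\lambda-s\in\overline C$. By periodicity and Lemma \ref{generators}(2), $\wt T_a$ is projective for $a\gg0$. Let $a\ge1$, and assume that $\wt T_{a+1}$ is projective. Then its summand $\wt Q_a$ is projective. Since $w_a>0$, we have
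\[
\re\lambda-(s-w_a\theta)\in C.
\]
By Corollary \ref{common}(2) and Theorem \ref{criterion}, $\wt Q_a$ is a generator. It is a summand of $\wt T_a$, which is therefore a generator, and hence projective by Lemma \ref{generators}(1). Descending induction gives:
\begin{equation}\label{T1}
\text{$\wt T_1$ is a projective generator whenever $\re\lambda-s\in\overline C$.}
\end{equation}
So its summand $\wt\cP_\lambda$ is projective, which proves (1). If $\re\lambda-s\in C$, then Theorem \ref{criterion} with $w=s$ proves (2).

For (3), fix one chamber $C_0$. The bundle $T_1$ for $C_0$ has the form $\Phi(L_\chi)$. By Theorem \ref{azumaya}(3) and Lemma \ref{lift}(1), it lifts to a compatible family $\cT$ that contains $\cP$ as a summand. The algebra $\End(\cT)$ does not depend on the chamber, and it has finite global dimension because $\cT$ is tilting on $X_{C_0}$. We now use two known results.
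\begin{itemize}
\item On a smooth connected variety with trivial canonical bundle, projective over an affine variety, a nonzero bundle without higher self-extensions is tilting if its endomorphism algebra has finite global dimension \cite[Proposition 2.2]{BK2}. So $\cT$ is tilting on every $X_C$.
\item For a tilting bundle $\cT$ and any $\lambda$, the algebra $\sH_\lambda(\cT)$ has finite global dimension and $\mathbb{R}\Gamma_C^\cT$ is an equivalence (\cite[\S5]{GL}, \cite[\S1.5]{L7}).
\end{itemize}

Suppose that $\lambda-s$ lies on no complexified wall. The walls are rational, so we can choose the $\Q$-linear map $\re$ so that $\re\lambda-s$ lies in some chamber. By (2), $\wt\cP_\lambda$ is a projective generator on that chamber, and hence so is $\wt\cT_\lambda$. Thus the idempotent of $\sH_\lambda(\cT)$ corresponding to $\cP$ generates the unit ideal. This condition does not involve the chamber. Composing $\mathbb{R}\Gamma^\cT_C$ with the resulting Morita equivalence proves (3). \hfill\qedsymbol

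\subsection{Proof of Theorem \ref{main tilting}}
Consider pairs consisting of a point $s\in\h_\Q$ and a sequence as in Proposition \ref{chain}, along which the number of summands of $Q_0$ is constant. This number is at most the rank of $K_0(\wh X)$, which is bounded. Choose a pair for which it is maximal.

Fix a chamber. By Proposition \ref{chain}(1), there is a rational $t\in(0,w_1)$ that is not a root of any nonzero $c_{1,P}$. Apply Proposition \ref{chain} to $s'=s-t\theta$, passing to a further subsequence. Use \eqref{large} for $s'$, and Proposition \ref{chain}(2) for $s$ with $j=(p-1)t$. They show that the bundle $Q_0$ for $s'$ is the sum of the $P$ with $c_{1,P}(t)\ne0$. These include all summands of the bundle $Q_0$ for $s$, and by maximality there are no others.

Do this for each chamber, and then choose $\cP$ and $\cT$ as in Section \ref{proof main}. By \eqref{expansion}, on each $X_C$ the class $\tau^{-1}e^{s-t\theta}$ is a combination of summands of $\cP$. If $\re\lambda-s\in\overline C$, then $\wt\cP_\lambda$ is projective by Theorem \ref{main}(1). It is a generator by Theorem \ref{criterion} with $w=s-t\theta$. Hence $\wt\cT_\lambda$ is a generator, and Lemma \ref{generators}(1) finishes the proof. \hfill\qedsymbol

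\subsection{Flag Varieties}\label{flags}
Let $X=T^*(G/B)$ and $s=0$. Then $\sA$ is the algebra of crystalline differential operators at the most singular twist. By \cite[Proposition 5.2.1]{BMR}, it is pulled back from an Azumaya algebra on the nilpotent cone. So $E$ is a sum of copies of one line bundle, which is trivial by self-duality. Thus $\cP_0=\cO$, and $\sH_\lambda(\cP_0)$ is a central reduction of $U(\mathfrak g)$. Theorem \ref{main} becomes the classical theorem, with dominance expressed through real parts.

\subsection{Symplectic Reflection Algebras}\label{sra section}
Let $Y=V/G$, and let $\mathcal W$ be the Weyl algebra of $V$. We recall three facts from \cite{BK2}, \cite[\S\S2, 3.1]{L2} and \cite{L5}.
\begin{enumerate}
\item We have $\mathcal W^G\cong A_s$ for a rational $s$.
\item In characteristic $p\gg0$, the completion of $\mathcal W_k$ at the origin is $G$-equivariantly isomorphic to $k[[V^{(1)}]]\otimes\End(F)$, for a representation $F$ of $G$ of dimension $p^n$. The indecomposable summands of a splitting bundle for the parameter $s$ correspond to the irreducible representations of $G$, with the multiplicities they have in $F$. A suitable sum of them lifts to a \emph{Procesi bundle}, that is, a tilting bundle with endomorphism algebra $\C[V]\rtimes G$.
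\item For this Procesi bundle $\cT$ there is an affine bijection $\lambda\mapsto c(\lambda)$ with $\sH_\lambda(\cT)\cong H_{1,c(\lambda)}$.
\end{enumerate}

\begin{proof}[Proof of Corollary \ref{sra}]
Take $s$ as in (1). The splitting bundle in (2) is $E(0)=\Phi(L_{(p-1)s})$, up to duality. The representation $\End(F)$ has the same Brauer character as the quotient of $k[V]$ by the $p$-th powers of linear forms. At $g\ne1$ this character is $O(p^{2n-2})$. So each irreducible representation $\rho$ has multiplicity $p^n\dim\rho/|G|+O(p^{n-1})$ in $F$.

By \eqref{large}, $Q_0$ contains every indecomposable summand of $E(0)$. So $\add\cP_s=\add\cT$ for a Procesi bundle $\cT$. On each chamber $Q_0$ is tilting and is a summand of $T_1$, so $\add Q_0=\add T_1$. By \eqref{T1} and (3),
\[
\Coh_C(\lambda)\simeq H_{1,c(\lambda)}\text{-mod}\qquad\text{whenever }\re\lambda-s\in\overline C.
\]
The closed chambers cover $\h_\R$, so this accounts for every $c$.
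\end{proof}

\section{Appendix: Centers and Brauer Groups}\label{appendix}
In this section we prove Theorem \ref{azumaya}. Results of this kind go back to \cite{BMR, BK2, BK3, K2}; see also \cite{KT, BV}. We need them for the reduction of a given complex quantization, and for all chambers at once, so we give direct arguments.

\subsection{Weights}
\begin{lemma}\label{weights}
The following hold over $\C$, and hence for all reductions.
\begin{enumerate}
\item $\Omega^1_X$ and $\Omega^1_X\otimes\Omega^1_X$ have no nonzero global sections of weight $\le0$.
\item $H^1(X,\Omega^1)$ has no negative weights, and $c_1$ identifies $\h$ with its part of weight zero.
\item The Kodaira--Spencer map of $\cX$ identifies $\h$ with the part of $H^1(X,T_X)$ of weight $-d$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the Bia\l ynicki-Birula stratification, as in \cite{Te}. Each stratum $\Sigma$ is an affine bundle over a smooth projective fixed component $F$. The weights on its normal bundle $\mathcal N$ along $F$ are positive.

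Let $F_0$ be the component in the open stratum. It is dominated by $\on{Proj}\C[Y]$, which is log Fano \cite{N2} and so rationally connected \cite{Z}. Thus $F_0$ has no nonzero covariant tensors of positive order. A section as in (1) restricts on the open stratum to the pullback of such a tensor, which proves (1).

If $\Sigma$ has codimension $c$, then $H^1_\Sigma(\Omega^1)$ is filtered by subquotients of the groups
\[
H^{1-c}\big(\Sigma,\Omega^1_X|_\Sigma\otimes\det\mathcal N\otimes\on{Sym}^i\mathcal N\big).
\]
Only $c=0$ and $c=1$ contribute, and no negative weights occur. In weight zero we get $H^1(F_0,\Omega^1)$ for $c=0$, and $H^0(F,\cO)$ for $c=1$. So the weight zero part has dimension at most $b_2(F_0)$ plus the number of divisorial strata, and this sum is $b_2(X)$. The map $c_1$ is injective, as one sees by restricting to complete curves. This proves (2).

Under the symplectic form, the Kodaira--Spencer map is the derivative of the period map followed by $c_1$. This gives (3).
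\end{proof}

\subsection{The Center}
Fix a reduction. Let $\cX'=\cX^{(1)}\times_{\h^{(1)}}\h$ be the Frobenius twist relative to $\h$. Then $\cO_{\cX'}$ is the Poisson center of $\cO_\cX$. Let $\Theta$ be the tangent sheaf of $\cX'$ over $\h$.

Filter by powers of the ideal of $0\in\h$. Weights on $X^{(1)}$ are multiplied by $p$, and $p\nmid d$. So in a weight that is a negative multiple of $d$, the graded pieces involve only cohomology of $X$ in weights that are negative multiples of $d$. In such a weight, Lemma \ref{weights} gives
\begin{equation}\label{vanishing}
H^0(\Theta)=H^0(\sEnd\,\Theta)=0,\qquad k[\h]\otimes\h^{(1)}\xrightarrow{\ \sim\ }H^1(\Theta),
\end{equation}
where the last map is the Kodaira--Spencer map of $\cX^{(1)}$.

\begin{prop}\label{center}
Define $a:\h\times\mathbb{A}^1\to\h^{(1)}$ by $a_i=\lambda_i^p-\hbar^{p-1}\lambda_i$, in coordinates given by a basis of $\Lambda$. The center $\cZ$ of $\cA$ is isomorphic to the $\hbar$-adic completion of the structure sheaf of $a^*\cX^{(1)}$. There is a unique such isomorphism that is equivariant, linear over $k[\h][[\hbar]]$, and the identity modulo $\hbar$. Over $U$ it does not depend on the chamber.
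\end{prop}
\begin{proof}
We first show that $\cZ\to\cO_{\cX'}$ is onto. Suppose that, on affine open sets, each $f\in\cO_{\cX'}$ has a lift $\wt f$ that is central modulo $\hbar^q$. This is true for $q=2$. Modulo $\hbar$, the derivation $\hbar^{-q}\on{ad}\wt f$ is a relative symplectic vector field, that is, a closed relative $1$-form.

Two lifts differ by some $\hbar^ig$, with $g$ central modulo $\hbar^{q-i}$. If $q-i\ge2$, then the symbol of $g$ lies in $\cO_{\cX'}$. Subtracting a lift of it that is central modulo $\hbar^q$ increases $i$ and leaves the form unchanged. If $i=q-1$, the form changes by an exact form. So its class in $\mathcal H^1(\Omega^\bullet_{\cX/\h})\cong\Omega^1_{\cX'/\h}$ depends only on $f$.

This class is a $k[\h]$-linear derivation in $f$. It is therefore a section of $\sEnd\,\Theta$, of weight $-(q-1)d$, and it vanishes by \eqref{vanishing}. So $\wt f$ can be corrected by a multiple of $\hbar^{q-1}$ to be central modulo $\hbar^{q+1}$. The corrections converge.

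Thus $\cZ$ is a flat graded deformation of $\cO_{\cX'}$. By \eqref{vanishing} and induction on the order in $\hbar$, it is pulled back from $\cX^{(1)}$ along a unique map $a$, by a unique isomorphism. Here $a$ is homogeneous of degree $p$, and $a_i(\lambda,0)=\lambda_i^p$.

By uniqueness, $\sigma$ gives $a(\lambda,-\hbar)=a(\lambda,\hbar)$. As $p$ is odd, $a(0,1)=0$. The bimodule $\wt L_\chi$ induces an automorphism of $\cZ$, which gives $a(\lambda+\hbar\chi,\hbar)=a(\lambda,\hbar)$. So $a_i(\lambda,1)-\lambda_i^p+\lambda_i$ vanishes on $\Lambda\otimes\F_p$. It has degree less than $p$, so it is zero.

Finally, sections of $\Theta$ over $U$ extend to $\cX'$. Hence the isomorphism is unique over $U$ as well.
\end{proof}

Uniqueness also shows that $\sigma$ and the twisting equivalences are linear over $\cO_{\cX^{(1)}}$.

The sheaf $\cA$ is locally free of rank $p^{2n}$ over $\cZ$. Left multiplications and the operators $\hbar^{-1}\on{ad}(g)$ reduce modulo $\hbar$ to functions and Hamiltonian vector fields, which generate $\sEnd_{\cO_{\cX'}}(\cO_\cX)$. By Nakayama's lemma they generate $\sEnd_\cZ(\cA)$. So $\cA\otimes_\cZ\cA^{\on{op}}\to\sEnd_\cZ(\cA)$ is onto after inverting $\hbar$.

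The scheme $a^*\cX^{(1)}$ is projective over a positively graded ring. By the existence theorem, graded coherent $\cZ$-modules are completions of equivariant coherent sheaves on it. Every nonempty closed invariant subset meets $\hbar=0$, so the algebraization of $\cA$ is Azumaya wherever $\hbar\ne0$. Restricting to $\lambda=0$ proves Theorem \ref{azumaya}(1).

\subsection{Splitting}
\begin{lemma}\label{brauer}
The Brauer group of $\wh X$ has no $p$-torsion.
\end{lemma}
\begin{proof}
By the Kummer sequence, it is enough to show that $\on{Pic}(\wh X)$ surjects onto $H^1_{\text{\'et}}(\wh X,\cO^\times/p)$. On the regular scheme $\wh X$ there is an exact sequence of \'etale sheaves \cite{Sh}
\[
0\to\cO^\times/p\xrightarrow{d\log}\Omega^1_{\on{cl}}\xrightarrow{1-\mathsf C}\Omega^1\to0,
\]
where $\mathsf C$ is the Cartier operator. The kernel of $\mathsf C$ is $\cO/\cO^p$, which has no higher cohomology. So $\mathsf C$ is surjective on $H^0$ and bijective on $H^1$. These groups are products of weight spaces, and $\mathsf C$ divides weights by $p$.

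On $H^0$ all weights are positive, by Lemma \ref{weights}(1). A geometric series in successive preimages under $\mathsf C$ then converges, so $1-\mathsf C$ is surjective there.

On $H^1$ all weights are nonnegative. An element of $\ker(1-\mathsf C)$ has weight zero, as one sees from its component of lowest positive weight. In weight zero, Lemma \ref{weights}(2) identifies both groups with $\Lambda\otimes k$, and $\mathsf C$ with the inverse of Frobenius. So the kernel is $\Lambda/p\Lambda$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{azumaya}(2) and (3)]
The class of $\sA$ is killed by $p^n$. By Lemma \ref{brauer}, $\sA\cong\sEnd(E)$ on $\wh X$. The bundle $E$ has no higher self-extensions, so it is $\Gm$-equivariant by \cite{V}.

Choose $\zeta\in k$ with $\zeta^d=-1$. Composing $\sigma$ with the action of $\zeta$ gives $\sA^{\on{op}}\cong\zeta^*\sA$. Hence $E^*\cong E\otimes\mathcal L$ for a line bundle $\mathcal L$. The rank of $E$ is odd, so taking determinants shows that $\mathcal L$ is a square. Tensoring $E$ with a square root proves (2).

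The map $a(-,1)$ is \'etale at $0$. So the algebraization of $\cA$ gives an Azumaya algebra on each $\wh\cX_C$ that extends $\sA$, and the $\wt L_\chi$ give modules over it. The bundle $E$ extends to $\wh\cX_C$. Since $H^1(\sA/\cO)=0$, its extension splits this algebra.

Over $U$, these algebras and modules are the sheaves attached to their global sections, and the latter can be computed on $U$. By Proposition \ref{center} they do not depend on $C$. Hence the splitting bundles agree over $U$ up to line bundles, which extend to the regular schemes $\wh\cX_C$. Choose $E$ self-dual on one chamber, and normalize the others to agree with it over $U$. Self-duality extends to $\wh\cX_C$ by rigidity, and then passes to the other chambers through $U$. This proves (3).
\end{proof}

\begin{thebibliography}{BMR}

\bibitem[ABM]{ABM} R. Anno, R. Bezrukavnikov, and I. Mirkovi\'c, Stability conditions for Slodowy slices and real variations of stability, {\em Mosc. Math. J.} {\bf 15} (2015), 187--203.

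\bibitem[BB1]{BB1} A. Beilinson and J. Bernstein, Localisation de $\mathfrak g$-modules, {\em C. R. Acad. Sci. Paris S\'er. I Math.} {\bf 292} (1981), 15--18.

\bibitem[BB2]{BB2} A. Beilinson and J. Bernstein, A generalization of Casselman's submodule theorem, in {\em Representation theory of reductive groups}, Progr. Math. 40, Birkh\"auser, 1983.

\bibitem[BK1]{BK1} R. Bezrukavnikov and D. Kaledin, Fedosov quantization in algebraic context, {\em Mosc. Math. J.} {\bf 4} (2004), 559--592.

\bibitem[BK2]{BK2} R. Bezrukavnikov and D. Kaledin, McKay equivalence for symplectic resolutions of quotient singularities, {\em Proc. Steklov Inst. Math.} {\bf 246} (2004), 13--33.

\bibitem[BK3]{BK3} R. Bezrukavnikov and D. Kaledin, Fedosov quantization in positive characteristic, {\em J. Amer. Math. Soc.} {\bf 21} (2008), 409--438.

\bibitem[BL1]{BL1} R. Bezrukavnikov and I. Losev, Etingof's conjecture for quantized quiver varieties, {\em Invent. Math.} {\bf 223} (2021), 1097--1226.

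\bibitem[BL2]{BL2} R. Bezrukavnikov and I. Losev, On dimension growth of modular irreducible representations of semisimple Lie algebras, in {\em Lie groups, geometry, and representation theory}, Progr. Math. 326, Birkh\"auser, 2018.

\bibitem[BMR]{BMR} R. Bezrukavnikov, I. Mirkovi\'c, and D. Rumynin, Localization of modules for a semisimple Lie algebra in prime characteristic, {\em Ann. of Math.} (2) {\bf 167} (2008), 945--991.

\bibitem[BV]{BV} E. Bogdanova and V. Vologodsky, On the Bezrukavnikov--Kaledin quantization of symplectic varieties in characteristic $p$, {\tt arXiv:2011.08259}.

\bibitem[BPW]{BPW} T. Braden, N. Proudfoot, and B. Webster, Quantizations of conical symplectic resolutions I: local and global structure, {\em Ast\'erisque} {\bf 384} (2016), 1--73.

\bibitem[BNT]{BNT} P. Bressler, R. Nest, and B. Tsygan, Riemann--Roch theorems via deformation quantization I, II, {\em Adv. Math.} {\bf 167} (2002), 1--73.

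\bibitem[EG]{EG} P. Etingof and V. Ginzburg, Symplectic reflection algebras, Calogero--Moser space, and deformed Harish-Chandra homomorphism, {\em Invent. Math.} {\bf 147} (2002), 243--348.

\bibitem[GL]{GL} I. Gordon and I. Losev, On category $\cO$ for cyclotomic rational Cherednik algebras, {\em J. Eur. Math. Soc.} {\bf 16} (2014), 1017--1079.

\bibitem[GS]{GS} I. Gordon and J. T. Stafford, Rational Cherednik algebras and Hilbert schemes, {\em Adv. Math.} {\bf 198} (2005), 222--274.

\bibitem[HK]{HK} Y. Hu and S. Keel, Mori dream spaces and GIT, {\em Michigan Math. J.} {\bf 48} (2000), 331--348.

\bibitem[K1]{K1} D. Kaledin, Symplectic singularities from the Poisson point of view, {\em J. Reine Angew. Math.} {\bf 600} (2006), 135--156.

\bibitem[K2]{K2} D. Kaledin, Derived equivalences by quantization, {\em Geom. Funct. Anal.} {\bf 17} (2008), 1968--2004.

\bibitem[KR]{KR} M. Kashiwara and R. Rouquier, Microlocalization of rational Cherednik algebras, {\em Duke Math. J.} {\bf 144} (2008), 525--573.

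\bibitem[KT]{KT} D. Kubrak and R. Travkin, Resolutions with conical slices and descent for the Brauer group classes of certain central reductions of differential operators in characteristic $p$, {\em Int. Math. Res. Not.} (2021).

\bibitem[L1]{L1} I. Losev, Isomorphisms of quantizations via quantization of resolutions, {\em Adv. Math.} {\bf 231} (2012), 1216--1270.

\bibitem[L2]{L2} I. Losev, On Procesi bundles, {\tt arXiv:1303.4617}.

\bibitem[L3]{L3} I. Losev, Abelian localization for cyclotomic Cherednik algebras, {\tt arXiv:1402.0224}.

\bibitem[L4]{L4} I. Losev, Wall-crossing functors for quantized symplectic resolutions: perversity and partial Ringel dualities, {\tt arXiv:1604.06678}.

\bibitem[L5]{L5} I. Losev, Derived equivalences for symplectic reflection algebras, {\tt arXiv:1704.05144}.

\bibitem[L6]{L6} I. Losev, On modular categories $\cO$ for quantized symplectic resolutions, {\tt arXiv:1712.07726}.

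\bibitem[L7]{L7} I. Losev, Localization theorems for quantized symplectic resolutions, {\tt arXiv:2103.11193}.

\bibitem[MN1]{MN1} K. McGerty and T. Nevins, Derived equivalence for quantum symplectic resolutions, {\em Selecta Math. (N.S.)} {\bf 20} (2014), 675--717.

\bibitem[MN2]{MN2} K. McGerty and T. Nevins, Compatibility of $t$-structures for quantum symplectic resolutions, {\em Duke Math. J.} {\bf 165} (2016), 2529--2585.

\bibitem[N1]{N1} Y. Namikawa, Poisson deformations and birational geometry, {\tt arXiv:1305.1698}.

\bibitem[N2]{N2} Y. Namikawa, A finiteness theorem on symplectic singularities, {\em Compos. Math.} {\bf 152} (2016), 1225--1236.

\bibitem[Sh]{Sh} A. Shiho, On logarithmic Hodge--Witt cohomology of regular schemes, {\em J. Math. Sci. Univ. Tokyo} {\bf 14} (2007), 567--635.

\bibitem[Te]{Te} C. Teleman, The quantization conjecture revisited, {\em Ann. of Math.} (2) {\bf 152} (2000), 1--43.

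\bibitem[Tu]{Tu} K. Tucker, $F$-signature exists, {\em Invent. Math.} {\bf 190} (2012), 743--765.

\bibitem[V]{V} V. Vologodsky, Appendix to R. Bezrukavnikov and M. Finkelberg, Wreath Macdonald polynomials and the categorical McKay correspondence, {\em Camb. J. Math.} {\bf 2} (2014), 163--190.

\bibitem[Z]{Z} Q. Zhang, Rational connectedness of log $\Q$-Fano varieties, {\em J. Reine Angew. Math.} {\bf 590} (2006), 131--142.

\end{thebibliography}

\end{document}
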